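# Infinite periodic quotients of mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of a surface of finite type and complexity at least two has an infinite quotient of finite exponent. More precisely, for every odd prime $p$, its level $p$ congruence subgroup has an infinite quotient whose exponent is a power of $p$. This replaces the partial periodic quotients of R. Coulon by periodic ones, and answers a question of N. V. Ivanov for all sufficiently divisible exponents.

## 1. Introduction

Given a group $H$ and an integer $n$, write $H^n$ for the subgroup generated by all $n$-th powers. The Burnside problem asks when $H/H^n$ is finite. For suitable $n$ this quotient is infinite if $H$ is free non-abelian [NA], or more generally non-elementary hyperbolic [IO]. It is always finite for $H=\mathrm{Sp}(2g,\mathbf Z)$ with $g\geq2$. N. V. Ivanov asked whether it is infinite for large $n$ when $H$ is the mapping class group $\mathrm{Mod}(S)$ of a surface [Iva2].

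**Earlier work.** L. Funar gave a positive answer for the closed surface of genus $2$ and large multiples of $360$. He also showed that in genus $g\geq3$ the quotient is trivial unless $4g+2$ divides $n$, so a divisibility condition cannot be avoided [Fun].

For general surfaces, two kinds of relations have been imposed separately. Building on the work of T. Delzant and M. Gromov [DG], R. Coulon constructed infinite quotients in which a fixed power of each pseudo-Anosov class is identified with a periodic or reducible class [Cou1]. He later extended the method to even exponents [Cou2]. Reducible classes keep their order in these quotients, which are therefore not periodic.

At the other end, the quotients by suitable powers of all Dehn twists are acylindrically, and even hierarchically, hyperbolic [Dah, DHS, BHMS]; see also [CSW]. They are not periodic either. J. Behrstock, M. Hagen, A. Martin and A. Sisto obtain non-elementary hyperbolic quotients, hence infinite periodic ones, provided that certain hyperbolic groups are residually finite [BHMS]. To our knowledge this hypothesis has not been verified, and a hyperbolic group which is not residually finite has been announced [OAI].

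**Periodic quotients.** Let $S$ be a connected oriented surface of genus $g$ with $m$ punctures, whose complexity $\xi(S)=3g+m-3$ is at least $2$. We denote by $\mathrm{Mod}(S)[p]$ the kernel of the action of $\mathrm{Mod}(S)$ on $H_1(S;\mathbf Z/p)$.

**Theorem 1.1.** *Let $p$ be an odd prime and $\Phi$ a finite subset of $\mathrm{Mod}(S)$. There exist a power $n$ of $p$ and a quotient $Q$ of $\mathrm{Mod}(S)$ with the following properties.*

1. *For every $f\in\mathrm{Mod}(S)[p]$, we have $f^n=1$ in $Q$.*
2. *Infinitely many elements of $Q$ are not images of periodic or reducible classes.*
3. *For every connected essential subsurface of positive complexity, the classes supported on it have infinite image in $Q$.*
4. *The set $\Phi$ embeds in $Q$.*

**Corollary 1.2.** *There is an integer $n\geq1$ such that $\mathrm{Mod}(S)/\mathrm{Mod}(S)^{n'}$ is infinite for every multiple $n'$ of $n$.*

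Indeed, one multiplies the integer of the theorem by the exponent of the finite group $\mathrm{Mod}(S)/\mathrm{Mod}(S)[p]$. As far as we know, the corollary is new for every closed surface of genus at least $3$.

**Strategy.** Following an idea of [DHS, BHMS], we treat subsurfaces by increasing complexity. Where [BHMS] needs a finite quotient, we use an infinite periodic one, provided by [Cou1]. To continue the induction we must show that the quotient of the next curve graph is hyperbolic, that the action on it is acylindrical, and that elliptic elements have bounded odd order.

The main tool is a Greendlinger lemma for relations supported on nested subsurfaces (Theorem 4.2). For powers of Dehn twists, statements of this kind are due to F. Dahmani [Dah] and to Dahmani, Hagen and Sisto [DHS]. From [DHS] we also borrow the method of lifting polygons by bending them. Our proof is an induction on the cost of certain nested words, which are a flexible substitute for the hierarchies of H. Masur and Y. Minsky [MM2].

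**Outline of the paper.** Section 2 reviews subsurfaces and selects a finite index subgroup. Section 3 introduces words, and Section 4 proves the Greendlinger lemma. Section 5 studies the action on the quotient of a curve graph. The induction is carried out in Section 6.

## 2. Geometry of subsurfaces

### 2.1. Domains

**Notations and vocabulary.** Curves are essential simple closed curves, up to isotopy. A *domain* is the isotopy class of a connected subsurface $Y$ whose boundary consists of curves, and which is an annulus or has complexity $\xi(Y)\geq1$. Annuli have complexity $0$, and $S$ is a domain. A curve *cuts* $Y$ if it cannot be isotoped off $Y$.

We write $Y\sqsubseteq F$ if $Y$ can be isotoped into $F$, and $Y\sqsubset F$ if moreover $Y\neq F$. An annulus *bounds* a non-annular domain $F$ if its core is a component of $\partial F$. The other domains $Y\sqsubset F$ are *interior* to $F$. Two domains which are neither nested nor disjoint *overlap*: the boundary of each cuts the other.

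Let $M_Y$ be the group generated by the Dehn twists about the curves contained in $Y$. It fixes every curve that does not cut $Y$. If $Y$ is an annulus, then $M_Y=\langle T_Y\rangle$ and we put $Z_Y=1$. Otherwise $Z_Y$ is the central subgroup generated by the boundary twists, and $M_Y/Z_Y$ is the pure mapping class group of the interior of $Y$.

Let $\mathcal C(Y)$ be the curve graph of $Y$, with the usual conventions in complexity $0$ and $1$ [MM2]. If $F$ is not an annulus, then $\mathcal C(F)$ is hyperbolic, and stable translation lengths of pseudo-Anosov classes have a positive lower bound [MM1]. The action of $M_F/Z_F$ on $\mathcal C(F)$ is acylindrical ([Bow]; the case of the Farey graph is classical). If $Y$ is interior to $F$, then some component of $\partial Y$ is a vertex of $\mathcal C(F)$, and every vertex at distance at least $2$ from it cuts $Y$.

**Standard domains.** For each non-annular $F$, choose a finite set $I(F)$ of interior domains which meets every $M_F$-orbit of interior domains. We also require that $Z_F$ and the groups $M_W$, $W\in I(F)$, generate $M_F$.

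Let $|h|_F$ be the word length of $h$ in $M_F/Z_F$ with respect to the union of these $M_W$. Each $M_W$ fixes a vertex of $\mathcal C(F)$, vertex stabilizers are bounded for $|\cdot|_F$, and the quotient graph is finite. Hence orbit maps are quasi-isometries from $(M_F/Z_F,|\cdot|_F)$ to $\mathcal C(F)$; compare [MM1, Section 7].

Take one domain in each $\mathrm{Mod}(S)$-orbit. Close this set under passing from $F$ to the members of $I(F)$ and to the annuli bounding $F$. The finitely many resulting domains are called *standard*.

Fix a finite set $\mu$ of curves containing a complete clean marking and the boundaries of the standard domains. For each standard non-annular $F$, we also include a representative of each $M_F$-orbit of multicurves of $F$. A curve is *short at* $x\in\mathrm{Mod}(S)$ if it belongs to $x\mu$.

Unless stated otherwise, *bounded* means bounded in terms of $S$ and these choices. Two quantities are *comparable* if each is at most an affine function of the other, with bounded coefficients.

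### 2.2. Projections

Let $\pi_Y$ be the subsurface projection. Put $\pi_Y(x)=\pi_Y(x\mu)$, and let $d_Y(\cdot,\cdot)$ be the diameter of the union of two projections. It satisfies the triangle inequality. There is a constant $b$ with the following properties; see [MM2], and [Beh] for (S3).

* **(S1)** The projection of a multicurve has diameter at most $b$. If a curve cutting $Y$ is short at both $x$ and $y$, then $d_Y(x,y)\leq b$. For fixed $x$ and $y$, the supremum of $d_Y(x,y)$ over $Y$ is finite.
* **(S2)** Let $Y\sqsubset F$. If the endpoints of a geodesic of $\mathcal C(F)$ are short at $x$ and $y$ respectively, and all its vertices cut $Y$, then $d_Y(x,y)\leq b$.
* **(S3)** If $Y$ and $Z$ overlap and $d_Y(x,\partial Z)>b$, then $d_Z(x,\partial Y)\leq b$.
* **(S4)** For annuli there is a $\mathrm{Mod}(S)$-invariant signed twisting number $\mathrm{tw}_Y(\cdot,\cdot)$. Up to an error $b$, it is additive, its absolute value is $d_Y$, and $\mathrm{tw}_Y(x,T_Y^ex)=e$.

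**Lemma 2.1.** *After enlarging $b$, we have $d_Y(x,fx)\leq b$ in each of the following cases.*

1. *The class $f$ is supported on a union of pairwise disjoint domains, which are disjoint from $Y$ and in none of which $Y$ is nested.*
2. *We have $f\in M_F$, where $Y\not\sqsubseteq F$ and $\partial F$ is short at $x$.*

*Proof.* In case (1), if $Y$ is not an annulus then $f$ acts trivially on $\mathcal C(Y)$. If it is an annulus, its core is non-peripheral in the complement of the support. So $f$ fixes a curve $c$ crossing it, and $\mathrm{tw}_Y(c,fx)=\mathrm{tw}_Y(c,x)$. We conclude by (S4). In case (2), either $\partial F$ cuts $Y$ and (S1) applies, or we are in case (1). ∎

### 2.3. A finite index subgroup

Fix an odd prime $p$. The next lemma is a variation on the colouring of [BBF], in which we control the index.

**Lemma 2.2.** *There is a normal subgroup $G$ of $\mathrm{Mod}(S)$, of $p$-power index in $\mathrm{Mod}(S)[p]$, such that for every $g\in G$ and every curve $c$, either $gc=c$ or $gc$ crosses $c$.*

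*Proof.* The group $\pi=\pi_1(S)$ is conjugacy $p$-separable: non-conjugate elements stay non-conjugate in some finite $p$-quotient [Par]. There are finitely many $\mathrm{Mod}(S)$-orbits of pairs $(c,c')$ of distinct disjoint curves. Hence there is a characteristic finite $p$-quotient $\bar\pi$ of $\pi$, mapping onto $H_1(S;\mathbf Z/p)$, in which $c'$ is never conjugate to $c^{\pm1}$.

Let $G$ be the kernel of $\mathrm{Mod}(S)\to\mathrm{Out}(\bar\pi)$. The automorphisms of a finite $p$-group acting trivially on its Frattini quotient form a $p$-group. Thus $\mathrm{Mod}(S)[p]/G$ is a $p$-group. ∎

Let $M_Y^\perp$ be generated by the twists about the curves that do not cut $Y$. It centralizes $M_Y$. We put
$$P_Y=M_Y\cap G\,M_Y^\perp .$$
This is a normal subgroup of finite index of $M_Y$, containing $Z_Y$ and $G\cap M_Y$. We have $P_S=G$ and $P_{gY}=gP_Yg^{-1}$ for all $g\in\mathrm{Mod}(S)$.

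An element $f\in P_Y$ acts trivially on the image $V$ of $H_1(Y;\mathbf Z/p)$ in $H_1(S;\mathbf Z/p)$, and $f-1$ takes values in $V$. So $(f-1)^2=0$ and $f^p\in\mathrm{Mod}(S)[p]$. Consequently
$$f^{\,p\,[\mathrm{Mod}(S)[p]:G]}\in G\qquad\text{for all }f\in P_Y.\tag{2.1}$$

The elements of $\mathrm{Mod}(S)[p]$ are pure [Iva1]. Each is a product of pseudo-Anosov classes and non-zero twist powers, supported on pairwise disjoint non-nested domains. If it preserves a domain $A$, each of these domains is nested in $A$ or disjoint from $A$. Hence, for $A$ non-annular, every $u\in P_A$ can be written
$$u=z\prod_{U\in\mathcal A(u)}u_U,\qquad z\in Z_A,\quad u_U\in P_U.\tag{2.2}$$
Here the *active domains* $U\in\mathcal A(u)$ are pairwise disjoint and non-nested, each is equal or interior to $A$, and $u_U$ is loxodromic on $\mathcal C(U)$. We call $u$ *reducible* if $A\notin\mathcal A(u)$. If $u$ is not reducible, Lemma 2.2 shows that $Y$ and $uY$ overlap for every $Y$ interior to $A$.

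## 3. Words

Until the end of Section 5 we fix a standard non-annular domain $A$, and put $X=\mathcal C(A)$. The elements of $M_A$ are also called *points*. A *base point at* a vertex $\alpha$ of $X$ is a point at which $\alpha$ is short. For $Y\sqsubset A$ we put
$$\sigma_Y(x,y)=\sup\{d_F(x,y)\ :\ F\sqsubseteq A,\ Y\text{ bounds }F\},$$
with $\sigma_Y=0$ if there is no such $F$. We need this quantity because a long path in $\mathcal C(F)$ can accumulate twisting around $\partial F$. Note that $\sigma_Y(x,fy)=\sigma_Y(x,y)$ for $f\in M_Y$.

A curve which crosses an annulus cuts all the domains that it bounds. So (S2) gives the following.

**Lemma 3.1.** *Let $x,y$ be base points at the ends of a geodesic of $X$, and let $Y\sqsubset A$. Either $M_Y$ fixes a vertex of the geodesic, or both $d_Y(x,y)$ and $\sigma_Y(x,y)$ are at most $b$.*

### 3.1. Definitions

Words are defined by induction on their *type*, which is a standard domain.

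* If $W$ is an annulus, a word of type $W$ is a *letter* $T_W^e$, with $e\in\mathbf Z$. Its *length* is $0$ if $e=0$, and $|e|+1$ otherwise.
* If $F$ is not an annulus, a word of type $F$ is a sequence of $m\geq0$ words with types in $I(F)$, called its *children*, followed by one letter for each annulus bounding $F$. Its *length* is $m$.

The *nodes* of a word are all the words occurring in this recursive description. They include the letters and the word itself, which is the *root*. The *level* of a node is the complexity of its type. Its *value* is the product of its letters. Every element of $M_F$ is the value of a word of type $F$.

A *word from $x$ to $y$* is a word of type $A$ with value $x^{-1}y$. A *position* is a place between two letters, or one of the two ends. It defines a point, namely $x$ times the product of the preceding letters. Each node has an *entry* and an *exit* position.

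The *domain* of a node of type $W$ with entry $s$ is $Y=sW$, and we speak of a *$Y$-node*. The multicurve $\partial Y$ is short at all its positions, and the nodes inside it have domains nested in $Y$. We say that a node is *bounded by* an annulus $Z$ if its domain is. It then contains a $Z$-letter, possibly with exponent $0$.

The *cost* of a word is the vector $(c_{\xi(A)},\dots,c_0)$, where $c_j$ is the total length of the nodes of level $j$. Costs are well ordered lexicographically. Let $\ell(x,y)$ be the least cost of a word from $x$ to $y$, and call the words realizing it *minimal*. Let $\ell^{>k}(x,y)$ consist of the coordinates of $\ell(x,y)$ of index greater than $k$.

A word is *taut* if each non-annular node, of type $F$ and value $h$, has length $|h|_F$. Minimal words are taut. A word is *$k$-minimal* if it is taut and its cost above level $k$ is $\ell^{>k}(x,y)$. If only the second condition holds, the nodes of level greater than $k$ already have the required length. The word then becomes $k$-minimal after rewriting its maximal nodes of level at most $k$, without changing their values. We do this without comment.

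**Bending.** Consider a $Y$-node with entry $s$ and value $h$, and let $f\in M_Y$. To *bend* the node by $f$ is to replace it by a taut word of the same type with value $(s^{-1}fs)h$. All later positions are multiplied by $f$. The result is a word from $x$ to $fy$ with the same cost above level $\xi(Y)$.

If we bend two disjoint nodes, by $f$ and $\gamma$ respectively, the new endpoint is
$$f'(\gamma y)=\gamma'(fy),\qquad (f',\gamma')=(f,\,f\gamma f^{-1})\ \text{ or }\ (\gamma f\gamma^{-1},\,\gamma),\tag{3.1}$$
according to which node comes first.

**Merging.** Suppose that two nodes with values $h,h'$ have the same domain $Y$, and let $a$ be the product of the letters between them. Then $a$ maps the type of the second to the type of the first. We may replace their values by $h\,ah'a^{-1}$ and $1$ without changing the value of the word.

If $Y$ is not an annulus, we then delete the second node. Its parent gets shorter, so the cost above level $\xi(Y)$ drops. If the nodes are letters with non-zero exponents, the cost drops at level $0$.

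**Traces.** For each standard non-annular $F$, fix a vertex $c_F\in\mu$ of $\mathcal C(F)$. The *trace* of a node of type $F$ is the sequence $s_0c_F,\dots,s_mc_F$, where $s_0,\dots,s_m$ are the positions delimiting its children. There is a bounded $\kappa$ such that the following are $(\kappa,\kappa)$-quasi-geodesics.

* The traces in a taut word.
* The trace of the root of $w^k$, the word obtained by repeating $k$ times the children of a taut word $w$. Here we assume that the value $g$ of $w$ is pseudo-Anosov on $A$, and that $|g|_A$ is least in its $M_A$-conjugacy class.

Indeed, in the second case we have a $|g|_A$-local geodesic in a hyperbolic Cayley graph. If $|g|_A$ is large, we use the stability of local geodesics. Otherwise we use the lower bound on stable translation lengths.

Call a word *straight* if all its traces are $(\kappa,\kappa)$-quasi-geodesics. In such a word, the length of a $Y$-node with entry $s$ and exit $t$ is comparable to $d_Y(s,t)$.

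### 3.2. Reading projections in a word

A node *meets* the segment between two positions if it contains a letter of this segment.

**Proposition 3.2.** *There is a non-decreasing function $B$ with the following property. Let $s,t$ be positions in a straight word, with $s$ before $t$, and let $Y\sqsubset A$. Assume that the nodes which are bounded by $Y$ and meet $[s,t]$ have length at most $\lambda$.*

1. *If the $Y$-nodes meeting $[s,t]$ also have length at most $\lambda$, then $d_Y(s,t)\leq B(\lambda)$.*
2. *If $Y$ is an annulus, then $\mathrm{tw}_Y(s,t)$ differs by at most $B(\lambda)$ from the sum of the exponents of the $Y$-letters in $[s,t]$.*

*Proof.* We prove both statements for the part of $[s,t]$ lying in a given node, by induction on its level. Let $F$ be the domain of the node.

If $Y\not\sqsubseteq F$, the node contains no $Y$-node, and Lemma 2.1(2) applies. If $Y=F$ is an annulus, we use (S4). If $Y=F$ is not an annulus, or if $Y$ bounds $F$, the node consists of at most $\lambda$ children and boundedly many letters. We apply the induction hypothesis to each of them and add the errors.

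Suppose that $Y$ is interior to $F$, and let $e\subset\partial Y$ be a vertex of $\mathcal C(F)$. The trace is a quasi-geodesic. We can therefore remove a block of boundedly many consecutive children, so that every geodesic joining two trace vertices on the same side of the block stays far from $e$.

The boundary of the domain of a child is close to the corresponding trace vertex. So $Y$ is not nested in the domain of any child outside the block, and these children contain no $Y$-node. By (S2) and Lemma 2.1(2), the positions on either side of the block project to a bounded subset of $\mathcal C(Y)$. We apply the induction hypothesis to the children in the block and to the final letters. ∎

Put $B_0=B(0)$.

**Corollary 3.3.** *Let $w$ be a taut word from $x$ to $y$, let $Y\sqsubset A$, and put $k=\xi(Y)$.*

1. *If $d_Y(x,y)>B_0$ or $\sigma_Y(x,y)>B_0$, then $w$ has a $Y$-node. In this case $\ell^{>k}(x,fy)\leq\ell^{>k}(x,y)$ for all $f\in M_Y$.*
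2. *If $k\geq1$ and $w$ is $k$-minimal, then $w$ has at most one $Y$-node. If there is one, its entry $s$ and exit $t$ satisfy $d_Y(x,s)\leq B_0$ and $d_Y(t,y)\leq B_0$.*
3. *If $w$ is $0$-minimal, then $\sigma_Y(x,y)$ is comparable to the largest length of a node bounded by $Y$.*

*Proof.* A word without $Y$-node has no node bounded by $Y$. Proposition 3.2, applied to $Y$ and to the domains it bounds, gives the first part of (1). The second part follows by bending a minimal word. Uniqueness in (2) follows by merging, and the estimates from Proposition 3.2. Point (3) follows from (1) and (2), the case of the root being immediate. ∎

**Lemma 3.4.** *For every $C$ there is $D(C)$ with the following property. Let $Y\sqsubset A$ and $f\in M_Y$. Assume that*
$$d_Y(x,fy)\leq C,\qquad\sigma_Y(x,y)\leq C,\qquad d_Y(x,y)\geq D(C).$$
*Then every minimal word from $x$ to $y$ has a $Y$-node which gets shorter when bent by $f$. In particular $\ell(x,fy)<\ell(x,y)$.*

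*Proof.* By Corollary 3.3(3), the nodes bounded by $Y$ have length bounded in terms of $C$. By merging, at most one $Y$-node has positive length. By Proposition 3.2 there is one if $D(C)$ is large. Its entry $s$ and exit $t$ are such that $d_Y(x,s)$ and $d_Y(t,y)$ are bounded in terms of $C$. Hence so is $d_Y(s,ft)$, whereas $d_Y(s,t)$ tends to infinity with $D(C)$. ∎

## 4. Small cancellation over nested subsurfaces

Consider subgroups $R_Y\leq M_Y$, for $Y\sqsubset A$. We assume that $R_{gY}=gR_Yg^{-1}$ for all $g\in M_A$, and that $R_Z\leq R_Y$ whenever $Z\sqsubseteq Y$. Put
$$R_Y^-=\langle R_Z: Z\sqsubset Y\rangle,\qquad R_Y^*=R_Y\setminus R_Y^-,\qquad N=R_A^- .$$
The family is *$L$-deep at $Y$* if each element of $R_Y^*$ moves every vertex of $\mathcal C(Y)$ by at least $L$. We assume this for all $Y\sqsubset A$. An element of $R_Y^*$ is called a *move of level $\xi(Y)$*. The moves generate $N$.

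**Definition 4.1.** A *$C$-shortcut* for $(x,y)$ is a pair $(Y,\gamma)$, with $Y\sqsubset A$ and $\gamma\in R_Y^*$, such that $d_Y(x,\gamma y)\leq C$ and $\sigma_Y(x,y)\leq C$.

In this situation $d_Y(x,y)\geq L-C$. If $L\geq C+D(C)$, Lemma 3.4 gives
$$\ell(x,\gamma y)<\ell(x,y).\tag{4.1}$$
From now on, $L$ is assumed to exceed finitely many constants, which depend only on $p$ and on the choices of Section 2. In particular, (4.1) holds for every value of $C$ that we use.

**Theorem 4.2 (Greendlinger lemma).** *There is a bounded constant $C_0$ such that, if $L$ is large enough, then $(x,y)$ has a $C_0$-shortcut for every point $x$ and every $y\in Nx\setminus\{x\}$.*

*Proof.* Fix $x$, and write $\ell(y)$ for $\ell(x,y)$. Choose $K_0>b+B_0$. By Corollary 3.3(3) there is $\lambda$ such that, whenever $\sigma_Y(x,y)\leq K_0$, the nodes bounded by $Y$ in a $0$-minimal word from $x$ to $y$ have length at most $\lambda$. Choose $K>K_0+B(\lambda)$, and put $C_1=K+2B(\lambda)+3b$.

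**Certificates.** Let $Z\sqsubset A$, $j=\xi(Z)$ and $\gamma\in R_Z^*$. Let $w$ be a $j$-minimal word from $x$ to $y$. We call $(w,Z,\gamma)$ a *certificate for $y$, pointing to $\gamma y$*, in the following cases.

* We have $j\geq1$, and $w$ has a $Z$-node whose entry $s$ and exit $t$ satisfy $d_Z(s,\gamma t)\leq C_1$.
* We have $j=0$ and $\gamma=T_Z^{-e}$. The nodes bounded by $Z$ have length at most $\lambda$, and the sum of the exponents of the $Z$-letters is within $C_1$ of $e$.

By Proposition 3.2 and Corollary 3.3, there is a bounded $C_0\geq K$ such that $(Z,\gamma)$ is then a $C_0$-shortcut for $(x,y)$.

Let $\mathcal D$ be the smallest set that contains $x$ and every point having a certificate pointing into $\mathcal D$. It suffices to show that $\mathcal D=Nx$, which follows from the next claim.

> If $y\in\mathcal D$ and $f\in R_Y^*$ is a move of level $k$, then $y''=fy$ belongs to $\mathcal D$.

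Let $r(y,k)$ be obtained from $\ell(y)$ by replacing the coordinates of index at most $k$ by $\infty$. We argue by induction on the pair $(r(y,k),\ell(y))$, ordered lexicographically. Thus we may assume the claim for $\tilde y\in\mathcal D$ and moves of level $i$ in each of the following situations:

* **(a)** $i=k$ and $\ell(\tilde y)<\ell(y)$;
* **(b)** $i<k$ and $\ell^{>k}(\tilde y)\leq\ell^{>k}(y)$;
* **(c)** $i\geq k$ and $\ell^{>i}(\tilde y)<\ell^{>i}(y)$.

**Case 1.** *We have $d_Y(x,y)\leq K$ and $\sigma_Y(x,y)\leq K_0$.* Let $w''$ be a minimal word from $x$ to $y''$. Since $d_Y(x,y'')\geq L-K$, it has a $Y$-node. Then $(w'',Y,f^{-1})$ is a certificate pointing to $y$. This follows from Corollary 3.3(2) if $k\geq1$, and from Proposition 3.2(2) and (S4) if $k=0$.

Case 1 covers $y=x$. In the remaining cases, $y$ therefore has a certificate $(w,Z,\gamma)$ pointing to some $y'=\gamma y\in\mathcal D$. Put $j=\xi(Z)$. Every taut word from $x$ to $y$ has both a $Y$-node and a $Z$-node. Since $\ell(y')<\ell(y)$, hypothesis (a) shows that every move of level $k$ sends $y'$ into $\mathcal D$.

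Whenever we bend a $Y$-node by $f$ and a disjoint $Z$-node by $\gamma$, we write $y'''$ for the new endpoint. By (3.1),
$$y'''\in\mathcal D,\quad\text{and } y''\text{ is the image of }y'''\text{ under a move of level }j.\tag{4.2}$$

**Case 2.** *We have $j<k$.* If $Z\sqsubset Y$, then $y''=(f\gamma^{-1})y'$ and $f\gamma^{-1}$ is a move of level $k$, so we are done. Otherwise, a minimal word from $x$ to $y$ has a $Y$-node and a $Z$-node which are disjoint. Bending both gives $\ell^{>k}(y''')\leq\ell^{>k}(y)$. We conclude by (4.2) and (b).

**Case 3.** *We have $Y\sqsubseteq Z$.* Suppose first that $\gamma f^{-1}\in R_Z^-$. Then $Y=Z$, and $y''$ is reached from $y'$ by moves of level less than $k$, through points of $R_Zy$. By Corollary 3.3(1), hypothesis (b) applies to each of these moves.

Suppose now that $\gamma f^{-1}\in R_Z^*$. Then $d_Z(x,y)$ and $d_Z(x,y'')$ are both at least $L-C_0$, so $\ell^{>j}(y'')=\ell^{>j}(y)$. Bending a $Z$-node of $w$ by $f$ thus produces a $j$-minimal word $w''$. The triple $(w'',Z,\gamma f^{-1})$ is a certificate for $y''$ pointing to $y'$.

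**Case 4.** *We have $j\geq\max\{k,1\}$ and $Y\not\sqsubseteq Z$.* Take a $Y$-node of $w$. It is disjoint from the $Z$-node. Let $w''$ be obtained by bending it, and $w'''$ by bending both nodes. Let $Z'$ be the domain of the former $Z$-node in these two words. Above level $j$, both words have cost $\ell^{>j}(y)$.

If $\ell^{>j}(y''')<\ell^{>j}(y)$, we conclude by (4.2) and (c). Otherwise $w'''$ is $j$-minimal, and Corollary 3.3(2) gives $d_{Z'}(x,y''')\leq C_1+2B_0$. Hence $d_{Z'}(x,y'')>B_0$, and Corollary 3.3(1) gives $\ell^{>j}(y''')\leq\ell^{>j}(y'')$. So $w''$ is also $j$-minimal. It provides a certificate for $y''$ pointing to $y'''$.

**Case 5.** *We have $j=k=0$ and $Y\neq Z$.* Suppose first that $\sigma_Y(x,y)\leq K_0$ and $d_Y(x,y'')\leq K$. Then $(Y,f)$ and $(Z,\gamma)$ are both $C_0$-shortcuts. By Lemma 3.4 they shorten two distinct letters of a minimal word. Bending both gives $\ell(y''')<\ell(y)$, and we conclude by (4.2) and (a).

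Otherwise we define a domain $V$ as follows.

* If $\sigma_Y(x,y)>K_0$, let $V$ be a domain bounded by $Y$ with $d_V(x,y)=d_V(x,y'')>K_0$.
* If $\sigma_Y(x,y)\leq K_0$, let $V=Y$. Then $d_V(x,y)$ and $d_V(x,y'')$ both exceed $K$.

By Corollary 3.3(1), $\ell^{>0}(y'')=\ell^{>0}(y)$. So bending any $Y$-letter of $w$ by $f$ gives a $0$-minimal word $w''$. We will choose this letter, and $Z'\in\{Z,fZ\}$, so that the $Z'$-letters of $w''$ are exactly the former $Z$-letters of $w$.

This will finish the proof. Indeed, the nodes bounded by $Z'$ are then the former nodes bounded by $Z$, as one sees from their final letters. Their lengths and the sum of the exponents are unchanged. Hence $w''$ provides a certificate for $y''$ pointing to $y'''$.

If $Y$ and $Z$ are disjoint, then $fZ=Z$ and any $Y$-letter will do. Otherwise $V$ overlaps $Z$. Since $d_Z(x,y)>2b$, property (S3) gives $d_V(x,\partial Z)\leq b$ or $d_V(y,\partial Z)\leq b$.

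Assume that $d_V(x,\partial Z)\leq b$. We bend the last $Y$-letter and take $Z'=Z$. It suffices to check that no $Z$-letter comes after it, in $w$ or in $w''$. Suppose that one does. Let $s$ be its exit, and $\hat y\in\{y,y''\}$ the end of the word in question.

* If $V=Y$, Proposition 3.2 gives $d_V(s,\hat y)\leq B(\lambda)$. Thus $d_V(x,\hat y)\leq b+B(\lambda)<K$.
* If $V\neq Y$, the unique $V$-node contains a $Y$-letter and no $Z$-letter, so it precedes $s$. Thus $d_V(x,\hat y)\leq b+B_0<K_0$.

Both contradict the choice of $V$.

Assume finally that $d_V(y,\partial Z)\leq b$, so that also $d_V(y'',f\partial Z)\leq b$. We bend the first $Y$-letter and take $Z'=fZ$. The same estimates, applied to the initial segment, show that no letter with domain $Z$ or $fZ$ comes before it. ∎

## 5. The action on the quotient graph

We now specialize the family. Let $n_0\leq n_1\leq\cdots$ be powers of $p$, where $n_0$ is a multiple of the exponent in (2.1). Put
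$$R_Y=\big\langle f^{\,n_{\xi(Z)}}\ :\ Z\sqsubseteq Y,\ f\in P_Z\big\rangle.\tag{5.1}$$
This family is $\mathrm{Mod}(S)$-equivariant, and $R_Y\leq G\cap M_Y\leq P_Y$. In particular, statements proved for standard domains hold for all domains.

In this section only $n_0,\dots,n_{\xi(A)-1}$ are given, and we assume that the family is $L$-deep at every $Y\sqsubset A$. Put
$$N=R_A^-,\qquad E=P_A/N,\qquad \bar X=X/N.$$
Bars denote images in these quotients. The group $\bar Z_A$ is finite and central in $E$, and it acts trivially on $\bar X$.

### 5.1. The geometry of $\bar X$

Put $C_2=C_0+b$.

**Lemma 5.1.** *Let $x,y$ be base points at $\alpha,\beta$. If $(x,y)$ has no $C_2$-shortcut, then $d(\bar\alpha,\bar\beta)=d(\alpha,\beta)$.*

*Proof.* Among the elements $h\in N$ with $d(\alpha,h\beta)=d(\bar\alpha,\bar\beta)$, choose one minimizing $\ell(y,hy)$. Suppose that $h\neq1$, and let $(Y,\gamma)$ be a $C_0$-shortcut for $(y,hy)$.

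If $\gamma$ fixes a vertex of a geodesic $[\alpha,h\beta]$, then $d(\alpha,\gamma h\beta)\leq d(\alpha,h\beta)$. By (4.1), this contradicts the choice of $h$. Otherwise $d_Y(x,hy)$ and $\sigma_Y(x,hy)$ are at most $b$, by Lemma 3.1. Then $(Y,\gamma^{-1})$ is a $C_2$-shortcut for $(x,y)$, a contradiction. ∎

**Proposition 5.2.** *The graph $\bar X$ is hyperbolic, and $E$ contains two independent loxodromic elements.*

*Proof.* A geodesic triangle of $\bar X$ lifts to a concatenation of three geodesics, from a vertex $\alpha$ to $h\alpha$ with $h\in N$. Fix a base point $x$ at $\alpha$. Choose the lift and $h$ so as to minimize $\ell(x,hx)$.

If $h\neq1$, take a $C_0$-shortcut $(Y,\gamma)$ for $(x,hx)$. As $d_Y(x,hx)>3b$, Lemma 3.1 shows that $\gamma$ fixes a vertex of the lift. Applying $\gamma$ to the part after this vertex gives a lift ending at $\gamma h\alpha$, which contradicts (4.1). So the triangle lifts to a geodesic triangle of $X$, and is uniformly thin.

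Fix, independently of $L$, two independent pseudo-Anosov elements $g_1,g_2\in P_A$. By (S1) and (S2), the numbers $d_Y(1,g_i^k)$ have a common bound for $k\in\mathbf Z$ and $Y$ interior to $A$. A $C_2$-shortcut for $(x,y)$ at an annulus bounding $A$ requires $d_A(x,y)\leq C_2$. So, for $L$ large, two points of $\langle g_1\rangle\cup\langle g_2\rangle$ that are far apart in $X$ admit no $C_2$-shortcut. We conclude by Lemma 5.1. ∎

### 5.2. Elliptic elements

For the quotient of the mapping class group of the five-punctured sphere by powers of twists, a description of torsion related to the next statement is given in [MS].

**Proposition 5.3.** *Every element of $E$ is either loxodromic or the image of a reducible element. In the second case its order divides $n_{\xi(A)-1}$.*

*Proof.* The second assertion follows from (2.2). Let $g\in P_A$ be such that $Ng$, and hence $NZ_Ag$, contains no reducible element. Replace $g$ by an element minimizing $\ell(1,\cdot)$ among the $M_A$-conjugates of the elements of $NZ_Ag$. Let $w$ be a minimal word from $1$ to $g$. The final letters of its root have exponent $0$, and the words $w^k$ are straight.

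Consider the bi-infinite repetition of $w$. The shift by one period sends a $Y$-node $\nu$ to a $gY$-node $\nu^+$. Throughout the proof we ignore letters with exponent $0$.

*We claim that, for every interior domain $Y$, all the $Y$-nodes except at most one have bounded length.*

Let $\nu,\nu'$ be consecutive $Y$-nodes. Since $gY\neq Y$, the node $\nu^+$ is disjoint from $\nu'$. If $\nu'$ came before $\nu^+$, we could merge $\nu$ and $\nu'$ in every period. This would give a cheaper word whose value is conjugate to $g$. Hence $\nu^+$ lies between $\nu$ and $\nu'$. The same holds for the preceding pair of $Y$-nodes, if there is one, so $\nu^+$ is the only $gY$-node between $\nu$ and $\nu'$.

Let $s$ be the exit of $\nu$ and $t$ the entry of $\nu'$. The multicurve $\partial Y$ is short at both, and it cuts $gY$. Thus $d_{gY}(s,t)\leq b$. If $Y$ is not an annulus, Proposition 3.2, applied on both sides of $\nu^+$, bounds the length of $\nu^+$, which is that of $\nu$. So only the last $Y$-node can be long, and the claim holds for non-annular domains.

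Let now $Y$ be an annulus, and $F$ a domain bounded by $gY$. The core of $Y$ cuts $F$, so $d_F(s,t)\leq b$. An $F$-node contains neither $\nu$ nor $\nu'$, so it lies in $[s,t]$ as soon as it meets it. The claim for $F$ and Proposition 3.2 then bound the lengths of all these $F$-nodes. We can now bound the length of $\nu^+$ as before. This proves the claim.

Take $k$ with $d_A(1,g^k)>C_2$, and suppose that $(1,g^k)$ has a $C_2$-shortcut $(Y,\gamma)$. Then $Y$ is interior. Since $\sigma_Y(1,g^k)\leq C_2$, the claim and Proposition 3.2 bound the lengths of the nodes of $w^k$ bounded by $Y$.

Using them once more, we find a $Y$-node of $w^k$, with entry $s$ and exit $t$, such that $d_Y(1,s)$ and $d_Y(t,g^k)$ are bounded. Thus $d_Y(s,\gamma t)$ is bounded, whereas $d_Y(s,t)$ is at least $L$ minus a bounded constant. Multiply the value of the corresponding node of $w$ on the left by $s^{-1}\gamma s\in N$. This yields a cheaper word with value in $Ng$, a contradiction.

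By Lemma 5.1, $\bar g$ is loxodromic. ∎

### 5.3. Rotations

Acylindricity requires that non-central elliptic elements almost fix only bounded sets. We first reduce this to a special class of elements.

**Definition 5.4.** A *rotation of $A$* is an element $u\in P_A$ of the form $z\prod_Uu_U$, with $z\in Z_A$ and $u_U\in M_U$, such that:

* $U$ ranges over a non-empty family of pairwise disjoint, non-nested domains interior to $A$;
* each element of $R_Uu_U$ moves every vertex of $\mathcal C(U)$ by at least $L/p$.

A *pivot* of $u$ is a component of some $\partial U$ which is a vertex of $\mathcal C(A)$.

**Lemma 5.5.** *If $u\in P_A\setminus NZ_A$ is reducible, then $\langle u\rangle N$ contains a rotation.*

*Proof.* For $v$ reducible, put $J(v)=Z_A\prod_{U\in\mathcal A(v)}R_U$. This subgroup of $NZ_A$ is normalized by $v$, and the order of $v$ modulo $J(v)$ is a power of $p$. Note that $u\notin J(u)$.

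Consider the reducible $v\in\langle u\rangle N$ with $v\notin J(v)$. Choose one for which the vector counting the active domains by decreasing complexity is lexicographically least. Non-zero powers of $v$ have the same active domains, so we may assume that $v^p\in J(v)$. The set $\mathcal A(v)$ is not empty, since $v\notin Z_A$.

For each active $U$ we have $v_U^p\in R_UZ_U$. If $U$ is not an annulus, this is seen by restricting to its interior. If it is an annulus, it holds because all the other factors fix a curve crossing $U$.

Suppose that some $h\in R_Uv_U$ moves a vertex of $\mathcal C(U)$ by less than $L/p$. Then $h^p\in R_UZ_U$ moves it by less than $L$, so $h^p\in R_U^-Z_U$. If $U$ is an annulus, this forces $h=1$, and we put $h'=1$. Otherwise, Proposition 5.3 applied to $U$ provides a reducible element $h'$ of $P_U$ in $R_U^-h$.

Replacing the factor $v_U$ by $h'$ gives an element $v'\in R_Uv$. Its active domains are those of $v$, with $U$ replaced by domains properly nested in $U$. Hence $J(v')\leq J(v)$, and so $v'\notin J(v')$. This contradicts the choice of $v$. Thus $v$ is a rotation. ∎

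The next property is carried along the final induction, together with depth.

**Definition 5.6.** Let $Y$ be non-annular. The family is *rigid at $Y$* if the following holds. Let $u$ be a rotation of $Y$ with pivot $c$, let $\gamma\in R_Y$, and let $a$ be a vertex of $\mathcal C(Y)$ with $d(a,\gamma ua)\leq C_2$. Then $d(fa,c)\leq C_2/2+1$ for some $f\in R_Y$.

For the rest of this section, we assume that the family is rigid at every non-annular $Y\sqsubset A$.

**Proposition 5.7.** *Let $u$ be a rotation of $A$ with pivot $c$. For every vertex $\bar\beta$ of $\bar X$,*
$$d(\bar\beta,\bar u\bar\beta)\geq2\,d(\bar\beta,\bar c)-2.$$

*Proof.* Write $u=z\prod u_U$. Choose a point $x$ at which all the $\partial U$ are short. They are also short at $ux$. Choose a lift $\beta$ of $\bar\beta$, and a base point $y$ at $\beta$, so that $y$ minimizes $\ell(x,\cdot)$ on $Ny$.

Then multiply $u$ by elements of the groups $R_U$, and of the groups $R_Y$ with $Y$ bounding $A$, so as to minimize $\ell(y,uy)$. The result is a rotation with the same domains and the same image in $E$. By Lemma 2.1(1),
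$$d_U(y,uy)\geq L/p-b\quad\text{for every }U.\tag{5.2}$$
We claim that $(y,uy)$ has no $C_2$-shortcut. Suppose that $(Y,\gamma)$ is one.

**Case 1.** *The domain $Y$ bounds $A$ or is nested in some $U$.* By (4.1), the element $\gamma u$ contradicts the choice of $u$.

**Case 2.** *The domain $Y$ overlaps some $U$.* Let $V$ range over $Y$ and the domains that it bounds. All of them overlap $U$. By (5.2), one of $d_U(y,\partial Y)$ and $d_U(uy,\partial Y)$ exceeds $2b$. By (S1) and (S3), either $d_V(y,ux)\leq2b$ for all $V$, or $d_V(uy,x)\leq2b$ for all $V$.

In the first case, $(Y,\gamma)$ is a $(C_2+2b)$-shortcut for $(ux,uy)$, which we translate by $u^{-1}$. In the second case, $(Y,\gamma^{-1})$ is such a shortcut for $(x,y)$. Either way, (4.1) contradicts the choice of $y$.

**Case 3.** *Neither case applies.* Each $U$ is then interior to $Y$ or disjoint from it. Since $d_Y(y,uy)>b$, Lemma 2.1(1) shows that some $U$ is interior to $Y$.

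Let $u'$ be the product of the factors $u_U$ with $U$ interior to $Y$. The other factors lie in $M_Y^\perp$, which contains $M_A^\perp$, so $u'\in P_Y$. Thus $u'$ is a rotation of $Y$, and it acts on $\mathcal C(Y)$ as $u$ does. Let $c'$ be a pivot of $u'$, and $a\in\pi_Y(y)$.

We have $d(a,\gamma u'a)\leq C_2$. By rigidity, and since $c'$ is short at $x$, there is $f\in R_Y$ such that $d_Y(x,fy)$ is bounded. On the other hand, $d(a,u'a)\geq L-C_2$ and $u'$ fixes $c'$, so $d_Y(x,y)\geq(L-C_2)/2$. Lemma 3.4 now contradicts the choice of $y$.

This proves the claim. By Lemma 5.1, $d(\bar\beta,\bar u\bar\beta)=d(\beta,u\beta)$. By (5.2) and (S2), a geodesic $[\beta,u\beta]$ passes within distance $1$ of $c=uc$. Its length is therefore at least $2d(\beta,c)-2$. ∎

**Corollary 5.8.** *Let $u\in P_A$ be reducible, with $\bar u\notin\bar Z_A$. The set of vertices of $\bar X$ moved at most $r$ by $\bar u$ has diameter at most $n_{\xi(A)-1}r+2$.*

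*Proof.* By Lemma 5.5, some $\bar u^i$ with $0\leq i<n_{\xi(A)-1}$ is the image of a rotation. Apply Proposition 5.7 to it. ∎

### 5.4. Acylindricity

**Proposition 5.9.** *The action of $E$ on $\bar X$ is acylindrical.*

*Proof.* We first fix two bounded thresholds. By Corollary 3.3(2), there is $\lambda_1$ such that a non-annular $Y$-node of length greater than $\lambda_1$, in a $\xi(Y)$-minimal word from $x$ to $y$, forces
$$d_Y(x,y)>B_0+2b.\tag{5.3}$$
By Proposition 3.2(2), there is $\lambda_0\geq\lambda_1$ with the following property. In a taut word, (5.3) holds for an annulus $Y$ if the nodes bounded by $Y$ have length at most $\lambda_1$ and the sum of the exponents of the $Y$-letters has absolute value at least $\lambda_0-1$.

Call a node other than the root *long* if it is a letter of length greater than $\lambda_0$, or a non-annular node of length greater than $\lambda_1$.

Let $r\geq0$. Let $\bar\alpha_0,\bar\beta_0$ be vertices that are very far apart, and let $\Omega$ be the set of elements of $E$ moving both by at most $r$. We bound the cardinality of $\Omega$ independently of these vertices.

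**Choice of a window.** Take base points $x_0,y_0$ at lifts of the two vertices, so that $y_0$ minimizes $\ell(x_0,\cdot)$ on $Ny_0$. Let $w_0$ be a minimal word between them. We may assume that all letters whose domain bounds $A$ have exponent $0$, except the final letters of the root.

By (4.1) and Lemma 5.1, a geodesic between the two lifts maps to a geodesic of $\bar X$. The trace of the root stays close to it. By hyperbolicity, the elements of $\Omega$ move the images of the trace vertices by at most some $r'$, which does not depend on $\bar\alpha_0,\bar\beta_0$.

A *window* is a word formed by consecutive children of the root of $w_0$. A window from $x$ to $y$ has least cost among all words from $x$ to a point of $Ny$. Otherwise we could substitute a cheaper word for it in $w_0$.

Let $q$ be large compared with $r'$. Take $\xi(A)+2$ nested windows. The smallest has $q$ children, and each of the others extends the previous one by $q$ children on both sides. To each window associate the largest level of a long node in it, or $-1$ if there is none. Two consecutive windows have the same number $k$.

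Let $w$, from $x$ to $y$, be the larger of the two. Put $\alpha=xc_A$ and $\beta=yc_A$. If $k\geq0$, fix a long node $\nu$ of level $k$ in the smaller window. Its domain $V$ is interior to $A$.

A *leaf* is a maximal node of level at most $k$. A *variation* of $w$ is obtained by multiplying the value of each leaf, of type $W$ say, by an element of $R_W$, and rewriting the leaf tautly. Its value stays in the same coset of $N$, so every variation is $k$-minimal. If $k=-1$, the only variation is $w$.

**Lifting an element of $\Omega$.** Let $\bar u\in\Omega$. Consider the triples $(u_1,u_2,w')$, where $w'$ is a variation and $u_1,u_2$ are lifts of $\bar u$ with
$$d(\alpha,u_1\alpha)\leq r',\qquad d(\beta,u_2\beta)\leq r'.$$
Read from $u_1x$, the word $w'$ ends at a point $z\in Nu_2y$. Choose a triple minimizing $\ell(u_2y,z)$. We claim that $z=u_2y$.

If not, let $(Y,\gamma)$ be a $C_0$-shortcut for $(u_2y,z)$. In each of the following situations, (4.1) provides a better triple.

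* If $\gamma$ fixes a vertex of a geodesic $[\alpha,u_1\alpha]$, replace $u_1$ by $\gamma u_1$.
* If $\gamma$ fixes a vertex of a geodesic $[\beta,u_2\beta]$, replace $u_2$ by $\gamma^{-1}u_2$.
* If $Y$ is nested in the domain of a leaf of $w'$, bend this leaf by $\gamma$.

So none of them occurs. In particular $Y$ does not bound $A$. The nodes of $w'$ with domain $Y$, or bounded by $Y$, have level greater than $k$, and hence are not long. By Proposition 3.2, $d_Y(u_1x,z)$ and $\sigma_Y(u_1x,z)$ are at most $B(\lambda_0)$.

Applying Lemma 3.1 to the two geodesics, we see that $(Y,\gamma^{-1})$ is a $(C_0+2b+B(\lambda_0))$-shortcut for $(x,y)$. This constant does not depend on $r$ or $L$. So (4.1) contradicts the minimality of $w$, and the claim is proved.

**Counting.** If $k=-1$, then $u_1y=z=u_2y$. So $\bar u$ has a lift moving both $\alpha$ and $\beta$ by at most $r'$. Since $q$ is large, the acylindricity of $M_A/Z_A$ and the finiteness of $\bar Z_A$ bound the cardinality of $\Omega$.

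Assume that $k\geq0$. Let $V'\in Nu_1V$ be the domain of the node corresponding to $\nu$ in $w'$, read from $u_1x$. We show that
$$d_{V'}(u_1x,u_2y)>B_0+2b.\tag{5.4}$$
By minimality of $w$, the node $\nu$ cannot be shortened by multiplying its value by an element of $R_W$, where $W$ is its type. If $k\geq1$, this gives (5.4), by the choice of $\lambda_1$.

If $k=0$, every other $V'$-letter of $w'$ comes from a letter of $w$ with exponent $0$. Indeed, suppose that one comes from a letter with exponent $e'\neq0$, and let $e$ be the exponent of $\nu$. Merge the two letters in $w'$. Then change all exponents by multiples of $n_0$, so that these two letters have exponents $e+e'$ and $0$, and the others have their exponents in $w$. The result is cheaper than $w$ and has its value in the same coset of $N$, which is impossible.

Hence the sum of the exponents of the $V'$-letters is congruent to $e$ modulo $n_0$. By minimality of $w$, its absolute value is at least $|e|\geq\lambda_0-1$. So (5.4) follows from the choice of $\lambda_0$.

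There are at least $q$ children of the root on either side of $\nu$. As the trace of $w'$ is a quasi-geodesic, $\partial V'$ is far from $u_1\alpha$ and $u_2\beta$. Thus all the vertices of $[\alpha,u_1\alpha]$ and $[\beta,u_2\beta]$ cut $V'$. By (S2) and (5.4), $d_{V'}(x,y)>B_0$. So $V'$ is the domain of a node of level $k$ of $w$.

The number of such nodes is bounded in terms of $q$, because no node of higher level is long. Therefore, as $\bar u$ ranges over $\Omega$, the orbit $\bar u\cdot NV$ takes a number of values bounded in terms of $q$.

If $\bar u,\bar v\in\Omega$ give the same value, then $\bar u^{-1}\bar v$ has a lift preserving $V$, and this lift is reducible. Moreover $\bar u^{-1}\bar v$ moves $\bar\alpha_0$ and $\bar\beta_0$ by at most $2r$. These vertices are far apart, so Corollary 5.8 shows that $\bar u^{-1}\bar v$ lies in the finite group $\bar Z_A$. ∎

## 6. Periodic quotients

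### 6.1. The induction step

We use the construction of [Cou1] in the following form. A subgroup is called *loxodromic* if it has exactly two limit points.

**Proposition 6.1.** *Let $H$ act acylindrically and non-elementarily on a hyperbolic length space. Assume that its loxodromic subgroups are abelian, and that the orders of its elliptic elements divide an odd integer $m$. Let $r\geq0$. The following holds for every sufficiently large odd multiple $n$ of $m$.*

1. *Infinitely many elements of $H/H^n$ are not images of elliptic elements.*
2. *If $u$ is elliptic and $v\in H^nu$ moves some point by at most $r$, then $v=huh^{-1}$ for some $h\in H^n$.*

*Proof.* We apply [Cou1, Proposition 6.1 and Theorem 6.9], with $H$ as both the group and its normal subgroup. These results concern a non-elementary WPD action of a group without involution. They require the invariants $\nu$ and $A$ of that paper to be finite, and the injectivity radius to be positive. All this holds here, by [Cou1, Section 6.2].

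They also require that $n$ be a multiple of an integer $e$, defined from the holomorphs of the maximal finite normal subgroups of loxodromic subgroups. This integer may be even in our situation, so we replace the requirement by the following one, which $H$ satisfies.

> $(*)$ Every loxodromic subgroup is isomorphic to $\mathbf Z\times F$, where $F$ is finite of exponent dividing $n$.

The integer $e$ enters the proof of [Cou1, Proposition 6.1] at three places, and $(*)$ serves at each of them.

* Two primitive elements $g,h$ of the same maximal loxodromic subgroup must satisfy $\langle g^n\rangle=\langle h^n\rangle$. This is clear in $\mathbf Z\times F$.
* The quotient of this subgroup by $\langle h^n\rangle$ must have exponent dividing $n$. This is also clear.
* The hypothesis must pass to the small cancellation quotient. By [Cou1, Proposition 5.25], each loxodromic subgroup of the quotient is isomorphic to a loxodromic subgroup of the original group. So $(*)$ is inherited.

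The construction starts by rescaling the space. We rescale enough that $r$ becomes smaller than $\rho_0/100$, where $\rho_0$ is the universal constant of [Cou1, Proposition 6.1]. We obtain quotients $H=H_0\to H_1\to\cdots$ acting on spaces $X_0,X_1,\dots$, with equivariant $1$-Lipschitz maps $X_i\to X_{i+1}$. Each kernel is generated by $n$-th powers.

By [Cou1, Theorem 6.9], every element of the direct limit has order dividing $n$ or is the image of an elliptic element of $H$, and infinitely many are not such images. Since $m$ divides $n$, the limit is $H/H^n$. This proves (1).

For (2) we use [Cou1, Proposition 5.19 and the proof of Corollary 5.20], which give the following. Suppose that two elements of $H_i$ have the same image in $H_{i+1}$, that one is elliptic, and that the other moves a point by less than $\rho_0/100$. Then they are conjugate by an element of the kernel of $H_i\to H_{i+1}$.

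In every $H_i$, the image of $u$ is elliptic and the image of $v$ moves a point by less than $\rho_0/100$. These images coincide for large $i$. By descending induction, they are conjugate in each $H_i$ by an element of the image of $H^n$. The case $i=0$ is (2). ∎

**Proposition 6.2.** *Let $j\geq1$. Assume that $n_0,\dots,n_{j-1}$ make the family (5.1) $L$-deep at all domains of complexity less than $j$, and rigid at the non-annular ones. Let $n_j$ be a sufficiently large power of $p$. Then, for every domain $A$ of complexity $j$, the family is $L$-deep and rigid at $A$, and infinitely many elements of $P_A/R_A$ are not images of reducible elements.*

*Proof.* By equivariance, it suffices to treat the finitely many standard domains $A$. By Propositions 5.2 and 5.9, the group $E=P_A/N$ acts acylindrically and non-elementarily on the hyperbolic graph $\bar X$. By Proposition 5.3, its elliptic elements are the images of the reducible ones, and their orders divide $n_{j-1}$.

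In particular $E$ has no involution. So a loxodromic subgroup has the form $F\rtimes\mathbf Z$, with $F$ finite. The elements of $F$ move the points of an orbit of $\mathbf Z$ by a uniformly bounded amount. By Corollary 5.8, $F$ lies in the central subgroup $\bar Z_A$. Thus loxodromic subgroups are abelian.

We apply Proposition 6.1 with $r=\max\{L,C_2\}$ and $n=n_j$. By (5.1), $R_A/N=E^{n_j}$. The last assertion is then Proposition 6.1(1).

If $\gamma\in R_A$ moves a vertex of $\mathcal C(A)$ by less than $L$, then Proposition 6.1(2), with $u=1$, gives $\bar\gamma=1$. That is, $\gamma\in R_A^-$. So the family is $L$-deep at $A$.

Finally, let $u,c,\gamma,a$ be as in Definition 5.6. By Proposition 6.1(2), $\bar\gamma\bar u=\bar h\bar u\bar h^{-1}$ for some $h\in R_A$. Hence $\bar u$ moves $\bar h^{-1}\bar a$ by at most $C_2$. Proposition 5.7 gives $d(\bar h^{-1}\bar a,\bar c)\leq C_2/2+1$. So some $f\in Nh^{-1}\subset R_A$ satisfies $d(fa,c)\leq C_2/2+1$, and the family is rigid at $A$. ∎

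### 6.2. Proof of Theorem 1.1

Choose $L$ large enough for Sections 4 and 5. By (S1), we may also assume that
$$L>C_0+d_Y(1,f^{-1}f')\quad\text{for all }f,f'\in\Phi\text{ and all domains }Y.$$
Choose a power $n_0$ of $p$ which is a multiple of the exponent in (2.1), and so large that the family is $L$-deep at the annuli. Proposition 6.2 then provides $n_1,\dots,n_{\xi(S)}$.

The subgroup $R_S$ is normal in $\mathrm{Mod}(S)$ and contained in $G$. We put
$$Q=\mathrm{Mod}(S)/R_S,\qquad n=n_{\xi(S)}\,[\mathrm{Mod}(S)[p]:G].$$

Point (1) holds because $R_S$ contains $G^{n_{\xi(S)}}$. Point (2) is the last assertion of Proposition 6.2 for $A=S$. Indeed, $P_S=G$ is torsion-free, and all the preimages of an element of $G/R_S$ lie in $G$.

Let $g\in R_S\setminus\{1\}$. If $g\in R_S^*$, then $d_S(1,g)\geq L$. Otherwise Theorem 4.2 provides a domain $Y$ with $d_Y(1,g)\geq L-C_0$. This proves (4).

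For (3), let $F\neq S$ be a standard non-annular domain. We show that every $g\in R_S\cap M_F$ lies in $R_F$. Such an element fixes a curve, so it belongs to $R_S^-$. We argue by induction on $\ell(1,g)$, computed with $A=S$.

If $g\neq1$, take a $C_0$-shortcut $(Y,\gamma)$ for $(1,g)$. Since $d_Y(1,g)>b$, Lemma 2.1(2) gives $Y\sqsubseteq F$. Thus $\gamma\in R_F$, and by (4.1) the induction hypothesis applies to $\gamma g$. Hence $R_S\cap M_F=R_F$. Consequently $P_F/R_F$ embeds in $Q$, and it is infinite by Proposition 6.2. ∎
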